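\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sn}{\par\smallskip\noindent}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sep}{^{\rm sep}}
\newcommand{\ec}{\prec_{\exists}}

\begin{document}
\title[Defectless fields beyond the tame case]{The model theory of henselian
defectless fields beyond the tame case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
Kuhlmann proved that the theory of a henselian defectless field of
characteristic $p$ is determined by the theories of its residue field and its
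value group if the former is perfect and the latter is $p$-divisible. We prove
a strong converse. For every other choice of a residue field and a nontrivial
value group, the theory of the henselian defectless fields with these
invariants is incomplete and hereditarily undecidable, and one of its models
interprets arithmetic. The corresponding result holds in mixed characteristic.
In particular, the natural adaptation of the axioms of $\Q_p$ to $\F_p((t))$,
which was known to be incomplete, is undecidable and has $2^{\aleph_0}$
completions. The fields we construct encode an arbitrary set in the approximation
properties of the additive polynomials $X^p-X-cY^{p^2}$.
\end{abstract}
\maketitle

\section{Introduction}
For a valued field $(K,v)$, we write $vK$ for the value group, $Kv$ for the
residue field and $\cO_v$ for the valuation ring. The value and the residue of
an element $a$ are $va$ and $av$. Throughout, $p$ is a prime and $K^p$ is the
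set of $p$-th powers in $K$.

A henselian field is {\bf defectless} if $[L:K]=(vL:vK)[Lv:Kv]$ for all its
finite extensions $L$. A valued field is {\bf maximal} if it has no proper
immediate extension, and {\bf algebraically maximal} if it has no proper
immediate algebraic extension. Maximal fields are henselian and defectless. In
residue characteristic $p$, the {\bf tame fields} are the henselian defectless
fields with perfect residue field and $p$-divisible value group
(\cite[Lemma~3.1 and Theorem~3.2]{K4}).

A class of valued fields satisfies the {\bf Ax--Kochen--Ershov Principle}
AKE$^\equiv$ if
\[
vK\equiv vL\ \wedge\ Kv\equiv Lv\quad\Longrightarrow\quad (K,v)\equiv(L,v)
\]
holds for its members. The principles AKE$^\prec$ and AKE$^\exists$ are the
versions for extensions, with $\prec$ and $\ec$ in place of $\equiv$. Results
of this type are known for three basic classes:
\sn
a) henselian fields of residue characteristic $0$ (\cite{AxK}, \cite{E});
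\sn
b) finitely ramified henselian fields of mixed characteristic (see \cite{ADJ});
\sn
c) tame fields (\cite{K4}; for generalizations see \cite{JK} and \cite{JKV}).
\sn
In mixed characteristic, some of these principles need additional structure.
All three classes consist of defectless fields. This is no accident: by
\cite[Lemma~5.5]{K4}, a field that is existentially closed in a maximal
immediate extension is henselian and defectless.

One therefore asks how much of the theory of tame fields survives for arbitrary
henselian defectless fields. The motivating example is $\F_p((t))$. Adapting
the axioms of $\Q_p$ to this field, one obtains the axiom system
\begin{quote}
(A$_t$)\quad $(K,v)$ is a henselian defectless field of characteristic $p$, its
residue field is $\F_p$, and its value group is a $\Z$-group with least
positive element $vt$.
\end{quote}
Kuhlmann \cite{K1} showed that (A$_t$) is not complete. He found a property of
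additive polynomials that holds in $\F_p((t))$ and fails in another model. This
leaves open the possibility that the completions of (A$_t$) can be classified
by some further manageable invariants, and that (A$_t$) is decidable. It also
leaves open whether the principles hold for other imperfect residue fields,
say separably closed ones. We show that none of this is the case.

Take a field $k$ of characteristic $p$, an ordered abelian group $\Gamma$, and
let $\pi$ be a positive element of $\Gamma$ or $\infty$. We denote by
$T(k,\Gamma,\pi)$ the theory of the henselian defectless fields $(K,v)$ with
$Kv\equiv k$ and $(vK,vp)\equiv(\Gamma,\pi)$. Thus $\pi=\infty$ is the case of
characteristic $p$. We call $(k,\Gamma,\pi)$ {\bf wild} if for every $n\geq1$
there is $\gamma\in\Gamma$ such that
\[
0<n\gamma<\pi,\qquad\mbox{and}\qquad \gamma\notin p\Gamma\ \mbox{ in case $k$ is
perfect.}
\]
For all other triples, the valuation of a saturated model is composed of
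valuations from the classes a), b) and c); see Proposition~\ref{nonwild}. A
theory is {\bf hereditarily undecidable} if all its subtheories in the same
language are undecidable. Our main theorem is:

\begin{theorem}\label{main}
If $(k,\Gamma,\pi)$ is wild, then $T(k,\Gamma,\pi)$ has a model $(F,v)$ such
that
\sn
a) $(\N,+,\cdot)$ is interpretable in $(F,v)$ with parameters,
\sn
b) $(F,v)$ is not elementarily equivalent to any maximal field, and it is not
existentially closed in any of its maximal immediate extensions.
\sn
Hence $T(k,\Gamma,\pi)$ is incomplete and hereditarily undecidable, and all
three AKE Principles fail for the class of its models.
\end{theorem}

In equal characteristic, the completeness and decidability theorems for tame
fields (\cite[Theorems~1.4 and~1.5]{K4}) thus become characterizations:

\begin{corollary}\label{converse}
Assume that $\Gamma\neq0$. Then $T(k,\Gamma,\infty)$ is complete if and only if
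$k$ is perfect and $\Gamma$ is $p$-divisible, that is, if and only if its models
are tame fields. It is decidable if and only if, in addition, the theories of
$k$ and $\Gamma$ are decidable.
\end{corollary}

For the axiom system (A$_t$) we have a more precise statement.

\begin{theorem}\label{laurent}
There is a formula $\varphi(x)$ in the language of valued fields with the
constant $t$ that has the following property. For every nonempty
$S\subseteq\F_p((t))$ there is a model $(K,v)\supset(\F_p((t)),v_t)$ of
{\rm (A$_t$)} with a definable coarsening $w$ such that $Kw=\F_p((t))$ and
$\varphi$ defines $\{x\in\cO_w\mid xw\in S\}$. In particular, {\rm (A$_t$)} is
hereditarily undecidable and has $2^{\aleph_0}$ completions.
\end{theorem}

These results do not settle whether $\F_p((t))$ itself is decidable. Nor do
they apply to the stronger axiom system obtained by adding extremality
(\cite{AK}, \cite[Open problem~10]{K5}). They show that the absence of defect
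yields no relative completeness or decidability theorem outside the known
cases.

Both theorems rest on an algebraic result. Take a valued field $(E,v)$ and a
polynomial $A$ over $E$ in $r$ variables. We say that $b\in E$ is
{\bf approached} by $A$ in $E$ if for every positive $\epsilon\in vE$ there is
an $r$-tuple $h$ in $E$ with $v(b-A(h))>-\epsilon$. We say that $b$ is
{\bf reached} by $A$ in a subring of $E$ if $v(b-A(h))\geq0$ for some tuple $h$
in this subring. If $b$ is approached but not reached in $E$, we call it a
{\bf gap} of $A$ in $E$. We set
\[
A_c(X,Y):=X^p-X-cY^{p^2}.
\]
For a field $k$ of characteristic $p$ and $t\in k\setminus k^p$, we set
$k_t:=\bigcap_{m}k^{p^m}(t)$. This field contains $\F_p(t)$, and it is equal to
$k$ if $[k:k^p]=p$.

\begin{theorem}\label{alg}
Take a field $k$ of characteristic $p$, an element $t\in k\setminus k^p$ and a
set $\Sigma\subseteq k_t\setminus k^p$ of cardinality at most $2^{\aleph_0}$.
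Then there is a henselian defectless field $K$ with
$k(s^\gamma\mid\gamma\in\R)\subset K\subset k((s^\R))$ such that for every
$c\in k\setminus k^p$,
\[
A_c\mbox{ has a gap in }K\quad\Longleftrightarrow\quad
c\in\Sigma\cdot(k^\times)^{p^2}.
\]
\end{theorem}

For the proof, we choose independent generic power series $x_a,y_a$ for
$a\in\Sigma$ and adjoin only $b_a=A_a(x_a,y_a)$ and its coordinates with
respect to $t$. The zeros of the polynomials $A_a$ act by translation on the
series and fix the elements we have adjoined. We show that every gap of a
polynomial $A$ gives rise to a nonzero homomorphism from this group to the zeros
of $A$. For polynomials in one variable there is no such homomorphism, and so
$K$ has no defect. For $A=A_c$ there is one only if
$c\in\Sigma\cdot(k^\times)^{p^2}$.

The idea of producing a defectless field in which an additive polynomial in
several variables has a gap is Kuhlmann's \cite{K1}. Our reduction of additive
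polynomials by their leading terms is in the spirit of \cite{DK}, and the
passage from immediate algebraic extensions to additive polynomials goes back to
Kaplansky \cite{Ka}. The curves $A_c=0$ are among the forms of the additive group
classified by Russell \cite{Ru}. What is new here is the determination of all
gaps in a whole family by means of the translation action.

\section{Valuation theoretical preliminaries}
\subsection{Some general facts}
We will use the following known results.
\sn
(F1) A valued field of characteristic $p$ is henselian and defectless if and
only if it is algebraically maximal and all its finite purely inseparable
extensions are defectless (\cite{K3}).
\sn
(F2) A composition of two valuations is maximal (respectively, henselian and
defectless) if and only if both components are (see \cite[Section~1]{AK}).
\sn
(F3) In a maximal field, every chain of cosets of $\cO_v$-submodules has a
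nonempty intersection (this is a reformulation of \cite[Theorem~4]{Ka}).
\sn
(F4) Every extension of the residue field of a valued field is realized by a
valued field extension with the same value group (cf.\ \cite[Theorem~2.14]{K2}).
\sn
(F5) A henselian field is separable-algebraically closed in its completion, and
a valued field of rank $1$ is dense in its henselization.
\smallskip

Let $E$ be a field of characteristic $p$ and $t\in E\setminus E^p$. For every
$m\geq0$, each $z\in E_t$ has a unique representation
\[
z=\sum_{0\leq i<p^m}t^i\,z_{m,i}^{\,p^m}\qquad(z_{m,i}\in E).
\]
The $z_{m,i}$ lie again in $E_t$. We call them the {\bf components} of $z$ of
level $m$, and write $z^{[m]}$ for their tuple. The map $z\mapsto z^{[m]}$ is an
additive bijection from $E_t$ onto the set of $p^m$-tuples in $E_t$. The
components of a product are polynomials over $\F_p[t]$ in the components of the
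factors, of the same level. Further,
\begin{equation}\label{level}
z_{m,i}=\sum_{0\leq j<p}t^j\,z_{m+1,\,i+jp^m}^{\,p}\,.
\end{equation}

\subsection{Admissible polynomials}
Let $(E,v)$ have residue characteristic $p$. We call a polynomial $A$ over
$\cO_v$ {\bf admissible} in the following two cases:
\sn
i) $A=A_c$ with $cv\notin(Ev)^p$;
\sn
ii) $E$ has characteristic $p$, and $A$ is an additive polynomial in one
variable whose leading coefficient is a unit.
\sn
Let $q_j$ be the degree of $A$ in its $j$-th variable, and let $A^+$ be the sum
of the corresponding leading terms. Thus $A_c^+=X^p-cY^{p^2}$. The reduction of
$A^+$ has only the trivial zero in $Ev$. For a tuple $h$ in $E$, we set
$\nu(h):=\min_jq_jvh_j$. Then
\begin{equation}\label{aniso}
\begin{array}{ll}
vA(h)=\nu(h)<v(A(h)-A^+(h)) &\mbox{ if }\nu(h)<0,\\[2pt]
vA(h)\geq0 &\mbox{ if }\nu(h)\geq0.
\end{array}
\end{equation}

\begin{lemma}\label{nogap}
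Let $(E,v)$ be maximal and $A$ admissible. If $vp+vb\geq0$, then $b$ is not a
gap of $A$ in $E$. In particular, there are no gaps if $E$ has
characteristic~$p$.
\end{lemma}
\begin{proof}
Suppose that $b$ is approached and $vb<0$. On the group $\{h\mid\nu(h)\geq vb\}$,
the polynomial $A$ is additive modulo $\cO_v$. For $0<\epsilon\leq-vb$, it
follows from (\ref{aniso}) that $\{h\mid v(b-A(h))>-\epsilon\}$ lies in this
group and is a coset of $\{h\mid\nu(h)>-\epsilon\}$. By (F3), applied to each
coordinate, these cosets have a common element $h$. It satisfies
$v(b-A(h))\geq0$.
\end{proof}

For the rest of this section, we fix $k$ and $t\in k\setminus k^p$, and a
polynomial $A$ that is admissible over the trivially valued field $k$. It
remains admissible over all power series fields with coefficients in $k$ or in
$k\sep$. We write $A^+(k)$ for the set of values of $A^+$ on tuples in $k$. From
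(\ref{aniso}) we obtain:
\begin{equation}\label{lead}
\begin{array}{c}
\mbox{if $b\in k((s^\R))$ is approached by $A$ and $vb<0$,}\\
\mbox{then the leading coefficient of $b$ lies in $A^+(k)$.}
\end{array}
\end{equation}
For a power $q\geq1$ of $p$, let $W_q$ be the set of all $A^+(h)$, where $h$ is
a tuple in $k$ with $h_j=0$ whenever $q_j>q$.

\begin{lemma}\label{lines}
If $d\in k$ and $d\,t^{eq}\in A^+(k)$ for all $e$ in a complete set of residues
modulo $\deg A$, then $d\in W_q$.
\end{lemma}
\begin{proof}
Since $A^+(k)$ is a vector space over $k^{\deg A}$, the hypothesis holds for all
$e\in\Z$. If $q\geq\deg A$, then $W_q=A^+(k)$, so assume that $q<\deg A$. If $A$
has one variable and $d\neq0$, then comparing $e=0$ and $e=1$ gives
$t^q\in k^{\deg A}$, which contradicts $t\notin k^p$.

Now let $A=A_c$. The quotient $A^+(k)/k^p$ has dimension $1$ over $k^{p^2}$.
Hence if $d'$ and $d't^p$ lie in $A^+(k)$, then $d'(\alpha+\beta t^p)\in k^p$
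for some $\alpha,\beta\in k^{p^2}$, not both zero. As $\alpha+\beta t^p$ is a
nonzero $p$-th power, we get $d'\in k^p$. For $q=p$ this shows $d\in k^p=W_p$.
For $q=1$ it shows that both $d$ and $dt$ lie in $k^p$, whence $d=0$.
\end{proof}

Let $\Delta$ be a $\Q$-subspace of $\R$, possibly zero. An additive polynomial
$\sum_qd_qT^q$ over $k((s^\Delta))$ will be called {\bf reduced} if for each $q$
with $d_q\ne0$, the leading coefficient of the series $d_q$ does not lie in
$W_q$.

\begin{lemma}\label{reduce}
For every additive $B\in k((s^\Delta))[T]$ there is a tuple $\rho$ of additive
polynomials over $k((s^\Delta))$ such that $B-A(\rho)$ is reduced.
\end{lemma}
\begin{proof}
Let $d_qT^q$ be a term of $B$. The sum of those terms of the series $d_q$ whose
coefficients lie in $W_q$ is of the form $A^+(h)$, where $h$ is a tuple in
$k((s^\Delta))$ with $h_j=0$ for $q_j>q$. Subtracting $A((h_jT^{q/q_j})_j)$
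removes these terms and otherwise changes only terms of degree less than $q$. We
do this for all $q$ in decreasing order.
\end{proof}

\section{The algebra of defectless fields with prescribed gaps}
In this section we prove Theorem~\ref{alg}. We fix $k$, $t$ and $\Sigma$ as in
that theorem. ``Admissible'' will mean ``admissible over $k$''.

\subsection{Generic series}
We work in $H:=k((s^\R))$ with its canonical valuation $v$. Let $K_0$ be the
union of the subfields $k((s^\Delta))$, where $\Delta$ runs through the finite
dimensional $\Q$-subspaces of $\R$. A family of series
\[
z_i=\sum_{n\geq n_i}t^n s^{-\delta_{i,n}}
\]
will be called {\bf generic} if each sequence $(\delta_{i,n})_n$ decreases
strictly to $0$ and all the $\delta_{i,n}$ together are linearly independent
over $\Q$.

Since $\R$ has dimension $2^{\aleph_0}$ over $\Q$, we can choose a generic family
consisting of two series $x_a,y_a$ for each $a\in\Sigma$, all starting at $n=0$.
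These series lie in $H_t$. Indeed, $z=\sum_nt^ns^{-\delta_n}$ has the components
\[
z_{m,i}=\sum_{j\geq0}t^j\,s^{-\delta_{i+jp^m}/p^m}.
\]
This formula also shows that for every $m$, the components of level $m$ of all
$x_a$ and $y_a$ form a generic family. We set
\begin{align*}
b_a&:=A_a(x_a,y_a)\in H_t\,,\\
\cP&:=K_0[\,x_a^{[m]},y_a^{[m]}\mid a\in\Sigma,\ m\geq0\,],\\
\cQ&:=K_0[\,b_a^{[m]}\mid a\in\Sigma,\ m\geq0\,]\ \subseteq\ \cP.
\end{align*}
By (\ref{level}), each element of $\cP$ is a polynomial over $K_0$ in a finite
generic tuple. We define $K$ to be the henselization in $H$ of the quotient
field of $\cQ$.

The ring $\cQ$ is dense in $K$. Indeed, each nonzero element of $\cQ$ is of the
form $ds^\gamma(1-g)$ with $d\in k$, $g\in\cQ$ and $vg>0$, so its inverse is a
limit of elements of $\cQ$. Now use (F5).

Take a finite generic tuple $z$ and $f\in K_0[Z]$. We may move finitely many
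initial terms of the $z_i$ into the coefficients of $f$, without changing the
element $f(z)$. We call this {\bf recentering}. By recentering we can make the
values $vz_i<0$ as close to $0$ as we wish. We can also achieve:
\begin{equation}\label{indep}
\begin{array}{c}
\mbox{$f$ has coefficients in $k((s^\Delta))$, where $\dim_\Q\Delta<\infty$, and}\\
\mbox{the exponents in $z$ are linearly independent modulo $\Delta$.}
\end{array}
\end{equation}
To see this, start with any $\Delta$ that satisfies the first line. Its
intersection with the span of the $\delta_{i,n}$ lies in the span of finitely
many of them. We remove initial segments containing these, and add the removed
exponents to $\Delta$.

We write $D_I$ for the Hasse derivatives, so that
$f(Z+T)=\sum_ID_If(Z)\,T^I$.

\begin{lemma}\label{free}
Let $z$ be a finite generic tuple and $0\neq f\in K_0[Z]$. Then $f(z)\neq0$, and
$vD_If(z)>vf(z)$ for all $I\neq0$.
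\end{lemma}
\begin{proof}
Recentering does not change the elements $D_If(z)$, so we may assume
(\ref{indep}). Then the monomials of $f$ have distinct values at $z$, and
$vf(z)$ is their minimum. Hence $vD_If(z)\geq vf(z)-\sum_iI_ivz_i>vf(z)$.
\end{proof}

\begin{proposition}\label{reached}
Let $A$ be admissible. If $b\in\cP$ is approached by $A$ in $H$, then it is
reached by $A$ in $\cP$.
\end{proposition}
\begin{proof}
If $\Lambda\subseteq\R$ satisfies $p\Lambda=\Lambda$, then the map
$\mathrm{pr}_\Lambda$ that keeps only the terms with exponent in $\Lambda$
commutes with $A$ and does not decrease values. So $\mathrm{pr}_\Lambda b$ is
approached along with $b$, by tuples with exponents in $\Lambda$.

Write $b=f(z)$ with a finite generic tuple $z$ in $\cP$, and
\[
f=f_0+\sum_IB_I(Z^I),
\]
where $f_0\in K_0$, the $B_I\in K_0[T]$ are additive, and $I$ runs through the
multi-indices that are not divisible by $p$. Let $N$ be the largest $|I|$ with
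$B_I\neq0$, and $N=0$ if there is none. We use induction on $N$. If $N=0$, then
$b$ lies in some $k((s^\Delta))\subset K_0$. It is approached in this maximal
field, hence reached by Lemma~\ref{nogap}.

Let $N>0$. Since the $B_I$ are additive, recentering changes only $f_0$ and the
$B_I$ with $|I|<N$. So we may assume (\ref{indep}). By Lemma~\ref{reduce}, after
subtracting from $b$ the value of $A$ at a tuple in $\cP$, we may also assume
that all $B_I$ with $|I|=N$ are reduced. We claim that the coefficients of these
$B_I$ have positive value.

Suppose not. Write $B_I=\sum d_qT^q$, and let $q$ be the largest index for which
$vd_q$ is minimal, so that $vd_q\leq0$. For each $i$ choose a term
$t^{l_i}s^{-\delta_{i,l_i}}$ of $z_i$, and set
\[
\delta:=\sum_iI_i\,\delta_{i,l_i}\,,\qquad e:=\sum_iI_i\,l_i\,,\qquad
\Lambda:=\{\alpha-p^j\delta\mid\alpha\in\Delta,\ j\in\Z\}.
\]
By (\ref{indep}), a term in the expansion of $f(z)$ has its exponent in $\Lambda$
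only if it comes from a monomial $Z^{p^jI}$ and uses only the chosen terms of the
$z_i$. Therefore
\[
\mathrm{pr}_\Lambda b=B_I(t^es^{-\delta}).
\]
If all $l_i$ are large enough, then $\delta$ is so small that this series has
the same leading term as $d_qt^{eq}s^{-q\delta}$, which has negative value. Let
$d$ be the leading coefficient of $d_q$. Then $d\,t^{eq}\in A^+(k)$ by
(\ref{lead}). Some $I_i$ is prime to $p$, so by varying $l_i$ we obtain all
residues $e$ modulo $\deg A$. Lemma~\ref{lines} yields $d\in W_q$. This
contradicts the assumption that $B_I$ is reduced, and the claim is proved.

After a further recentering, $vB_I(z^I)>0$ whenever $|I|=N$. We drop these
summands and apply the induction hypothesis.
\end{proof}

\subsection{The translation action}
Let $\kappa:=(k\sep)_t$, and for $a\in\Sigma$ let $G_a$ be the group of all
$(\xi,\eta)\in\kappa\times\kappa$ with $A_a(\xi,\eta)=0$. We set
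$G:=\prod_{a\in\Sigma}G_a$. An equation $A_a(x,y)=b$ implies
\begin{equation}\label{iterate}
x=x^{p^m}-\sum_{0\leq l<m}(b+ay^{p^2})^{p^l}\qquad\mbox{for all }m.
\end{equation}
Taking $b=0$, we see that for each $\eta\in\kappa$, all $p$ roots $\xi\in k\sep$
of $A_a(X,\eta)$ lie in $\kappa$.

For a finite subset $\Sigma_0\subseteq\Sigma$, a level $m$ and
$\tau=(\xi_a,\eta_a)_a\in G$, we write
\[
z^*:=(x_a,y_a^{[m]})_{a\in\Sigma_0}\,,\qquad
\tau^*:=(\xi_a,\eta_a^{[m]})_{a\in\Sigma_0}\,.
\]
We call a polynomial in the corresponding variables {\bf standard} if its degree
in the variable for each $x_a$ is less than $p$. By (\ref{iterate}), the
components $x_a^{[m]}$ lie in $\cQ[x_a,y_a^{[m]}]$. As
$x_a^p=x_a+b_a+ay_a^{p^2}$, it follows that
\begin{equation}\label{standard}
\mbox{each $g\in\cP$ is of the form $f(z^*)$ with $f$ standard over $\cQ$,}
\end{equation}
for suitable $\Sigma_0$ and all large $m$. The tuples $\eta_a^{[m]}$ range over
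all tuples in the infinite field $\kappa$, and for each of them there are $p$
choices for $\xi_a$. Hence
\begin{equation}\label{linind}
\begin{array}{c}
\mbox{the standard monomials in $\tau^*$, as functions on $G$,}\\
\mbox{are linearly independent over $k\sep$.}
\end{array}
\end{equation}

Let $K_0'$ and $\cP'\subset k\sep((s^\R))$ be defined like $K_0$ and $\cP$, with
$k\sep$ in place of $k$ and the same series $x_a,y_a$. By Lemma~\ref{free}, the
components of a fixed level are algebraically independent over $K_0'$. So in
view of (\ref{level}), each $\tau\in G$ defines a $K_0'$-automorphism
$\sigma_\tau$ of $\cP'$ by
\[
\sigma_\tau x_a^{[m]}=x_a^{[m]}+\xi_a^{[m]},\qquad
\sigma_\tau y_a^{[m]}=y_a^{[m]}+\eta_a^{[m]}.
\]
This is an action of $G$. Again by Lemma~\ref{free},
\begin{equation}\label{small}
v(\sigma_\tau g-g)>vg\qquad\mbox{for all nonzero }g\in\cP'.
\end{equation}
We have $\sigma_\tau b_a=b_a+A_a(\xi_a,\eta_a)=b_a$. By the uniqueness of
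components, $\sigma_\tau$ fixes $b_a^{[m]}$, and thus all of $\cQ$. For $g$ as in
(\ref{standard}), we obtain
\begin{equation}\label{taylor}
\sigma_\tau g-g=\sum_{I\neq0}D_If(z^*)\,(\tau^*)^I.
\end{equation}
By (\ref{linind}), the coefficients on the right are $k\sep$-linear combinations
of finitely many of the elements on the left. Consequently,
\begin{equation}\label{minval}
\min_{\tau\in G}v(\sigma_\tau g-g)=\min_{I\neq0}vD_If(z^*).
\end{equation}

\begin{lemma}\label{descent}
If $g\in\cP$ and $v(\sigma_\tau g-g)>0$ for all $\tau\in G$, then there is
$g_0\in\cQ$ with $v(g-g_0)>0$.
\end{lemma}
\begin{proof}
Write $g=f(z^*)$ as in (\ref{standard}). Let $z'$ be a tuple of finite initial
sums of the series in $z^*$, and set $g_0:=f(z')\in\cQ$. Then
$g_0-g=\sum_{I\neq0}D_If(z^*)(z'-z^*)^I$. By (\ref{minval}), this has positive
value once the values of $z'-z^*$ are close enough to $0$.
\end{proof}

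By a {\bf polynomial homomorphism from $G_a$ to $\ker A$} we mean a homomorphism
from $G_a$ to the group of zeros of $A$ over $k\sep$ whose coordinates are
standard polynomials over $k$ in $(\xi,\eta^{[m]})$, for some $m\geq2$.

\begin{proposition}\label{cocycle}
If an admissible polynomial $A$ has a gap in $K$, then for some $a\in\Sigma$
there is a nonzero polynomial homomorphism from $G_a$ to $\ker A$.
\end{proposition}
\begin{proof}
Since $\cQ$ is dense in $K$, there is a gap $b\in\cQ$. By
Proposition~\ref{reached}, there is a tuple $h$ in $\cP$ with $v(b-A(h))\geq0$.
We apply (\ref{small}) to $b-A(h)$ and find that $vA(\sigma_\tau h-h)>0$. By
(\ref{aniso}), the coordinates of $\sigma_\tau h-h$ have nonnegative value. So
\[
\chi(\tau):=(\sigma_\tau h-h)v
\]
is a zero of $A$. By (\ref{small}), the $\sigma_\tau$ preserve residues. Hence the
identity $\sigma_\tau\sigma_{\tau'}h-h=\sigma_\tau(\sigma_{\tau'}h-h)+(\sigma_\tau
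h-h)$ shows that $\chi$ is a homomorphism. By (\ref{taylor}) and (\ref{minval}),
its coordinates are standard polynomials over $k$ in $\tau^*$.

If $\chi$ were zero, Lemma~\ref{descent} would allow us to replace $h$ by a tuple
in $\cQ$, and $b$ would be reached in $K$. So $\chi\neq0$. As $\chi$ depends on
only finitely many factors of $G$, its restriction to one of them is nonzero.
\end{proof}

\subsection{Polynomial homomorphisms}
\begin{proposition}\label{homs}
Let $A$ be admissible, $a\in\Sigma$, and $\chi$ a nonzero polynomial homomorphism
from $G_a$ to $\ker A$. Then $A=A_c$ for some $c\in a\,(k^\times)^{p^2}$.
\end{proposition}
\begin{proof}
The homomorphism $\chi(\xi,\eta)-\xi\chi(1,0)$ vanishes on $\F_p\times\{0\}$. So
for fixed $\eta$ it takes the same value at all $p$ possible $\xi$. Being
standard, it does not involve $\xi$. Since $\kappa$ is infinite, we obtain
\[
\chi(\xi,\eta)=\xi\,\chi(1,0)+r(\eta^{[m]}),
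\]
where $\chi(1,0)$ is a tuple in $k$ and $r$ is a tuple of additive polynomials
over $k$.

Suppose first that $A$ has one variable. Then $\chi$ has finite image. An
additive polynomial with finite image on tuples in $\kappa$ is zero, so
$\chi(1,0)\neq0$. Set $r':=r/\chi(1,0)$. Applying $X^p-X$ to $\chi/\chi(1,0)$, we
see that $a\eta^{p^2}+r'^{\,p}-r'$ has finite image and therefore vanishes. Now we
substitute $\eta^{[m]}=(T,0,\ldots,0)$, so that $\eta=T^{p^m}$. A comparison of
leading coefficients gives $a\in k^p$, a contradiction.

Hence $A=A_c$ with $c\notin k^p$. Write $\chi(1,0)=(c_1,c_2)$, so that
$c_1^p-cc_2^{p^2}=c_1$. With $\beta:=a\eta^{p^2}$ we have $\xi^p=\xi+\beta$ and
$\xi^{p^2}=\xi+\beta+\beta^p$, whence
$A_c(c_1\xi,c_2\xi)=c_1\beta-cc_2^{p^2}\beta^p$. Thus
\begin{equation}\label{B}
A_c(r(\eta^{[m]}))=B(\eta),\quad\mbox{where }\
B(T):=cc_2^{p^2}a^p\,T^{p^3}-c_1a\,T^{p^2}.
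\end{equation}

By Lemma~\ref{reduce} with $\Delta=0$, there are additive $\rho_1,\rho_2\in k[T]$
such that $B':=B-A_c(\rho_1,\rho_2)$ is reduced. We claim that $B'=0$. Suppose
that it has the leading term $dT^q$. For $0\leq e<p^m$, we substitute $T$ for the
$e$-th component of $\eta$ and $0$ for the others. Then (\ref{B}) shows that
$B'(t^eT^{p^m})$ is the value of $A_c$ at a pair of additive polynomials over
$k$. Since $A_c^+$ has no nontrivial zero, the leading coefficient $d\,t^{eq}$
lies in $A_c^+(k)$. By Lemma~\ref{lines}, $d\in W_q$. This contradiction proves
the claim.

So $\rho_1^p-\rho_1-c\rho_2^{p^2}=B$. The leading terms of $\rho_1^p$ and
$c\rho_2^{p^2}$ cannot cancel, hence
\[
\rho_1=\alpha_0T+\alpha_1T^p+\alpha_2T^{p^2},\qquad\rho_2=\beta_0T+\beta_1T^p.
\]
The coefficients of $T$ and $T^p$ give $\alpha_0=\alpha_1=0$. The coefficient of
$T^{p^3}$ gives $\alpha_2^p=c\,(\beta_1^p+c_2^pa)^p$. As $c\notin k^p$, we get
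$\alpha_2=0$ and $\beta_1^p+c_2^pa=0$. As $a\notin k^p$, we get $c_2=0$, and
therefore $c_1\in\F_p$. If $c_1=0$, then $B=0$, so $r=0$ by (\ref{B}) and the same
comparison of leading terms in each variable. This is impossible as $\chi\neq0$.
So $c_1\in\F_p^\times$. Finally, the coefficient of $T^{p^2}$ gives
$c\beta_0^{p^2}=c_1a$, whence $c\in a\,(k^\times)^{p^2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{alg}}
If $A_c$ has a gap in $K$, then $c\in\Sigma\cdot(k^\times)^{p^2}$ by
Propositions~\ref{cocycle} and~\ref{homs}. For the converse, since
$A_{ad^{p^2}}(X,Y)=A_a(X,dY)$, it suffices to show that $b_a$ is a gap of $A_a$.
It is approached by means of the finite initial sums of $x_a$ and $y_a$. Suppose
that it is reached in $K$, and hence by a pair $(h_1,h_2)$ in $\cQ$. Then
$v(x_a-h_1)\geq0$ by (\ref{aniso}). For $\tau=(1,0)\in G_a$ we have
$\sigma_\tau(x_a-h_1)-(x_a-h_1)=1$, in contradiction to (\ref{small}).

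It remains to verify the two conditions of (F1). Take a power $q$ of $p$. By
(\ref{level}), the field $K_0K^q$ contains $\cQ$. So $K$ is both separable and
purely inseparable over it, that is, $K=K_0K^q$. Thus every finite subextension
of $K|K^q$ lies in $EK^q$ for some finite subextension $E$ of $K_1|K_1^q$, where
$K_1=k((s^\Delta))\subset K_0$. As $K_1$ is maximal with divisible value group,
\[
[EK^q:K^q]\ \leq\ [E:K_1^q]\ =\ [Ev:k^q]\ \leq\ [(EK^q)v:K^qv].
\]
Hence $EK^q|K^q$ is defectless, and so are its subextensions. Applying the
inverse of the Frobenius, we see that all finite purely inseparable extensions
of $K$ are defectless.

Now suppose that $\alpha\notin K$ lies in an immediate algebraic extension of
$K$. By (F5) and what we have just shown, $\alpha$ is not in the completion of
$K$. So the set $\{v(\alpha-x)\mid x\in K\}$ is bounded and has no maximum.
After multiplying $\alpha$ by a power of $s$, its supremum is $0$. For a nonzero
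$f\in K[X]$, let $d(f)$ be the largest $i$ for which $vD_if(\alpha)$ is minimal.
For the minimal polynomial of $\alpha$, this number is positive. We choose $f$
with $d(f)$ positive and as small as possible, and scale it so that
$\min_ivD_if(\alpha)=0$.

If $i>0$ and $vD_if(\alpha)=0$, then $i$ is a power of $p$. Otherwise there is
$j$ with $0<j<i$ and $\binom ij\neq0$ in $\F_p$, and the formula
$D_lD_jf=\binom{j+l}{j}D_{j+l}f$ gives $0<d(D_jf)<d(f)$. Therefore
\[
A(T):=\sum_{i>0}(D_if(\alpha))v\cdot T^i\ \in k[T]
\]
is admissible. Take $x\in K$ with $v(x-\alpha)$ so close to $0$ that
\[
v\bigl(f(x)-f(\alpha)-A(x-\alpha)\bigr)>0,
\]
and set $b:=A(x)-f(x)\in K$. Then $v(b-A(\alpha))\geq0$, so $b$ is approached by
$A$ in $K$. By Propositions~\ref{cocycle} and~\ref{homs}, $A$ has no gap in $K$.
Hence there is $h\in K$ with $vA(\alpha-h)\geq0$, and (\ref{aniso}) gives
$v(\alpha-h)\geq0$. This contradiction shows that $K$ is algebraically maximal.
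\qed

\section{The model theory of henselian defectless fields}
\subsection{Fields with given invariants}
Take a wild triple $(k,\Gamma,\pi)$. We may replace $(\Gamma,\pi)$ by an
$\aleph_1$-saturated elementary extension. Then there is $\gamma>0$ with
$n\gamma<\pi$ for all $n$, and with $\gamma\notin p\Gamma$ if $k$ is perfect.
Again by saturation, there is an element $\delta$ that is divisible by all $n$
and satisfies $n\gamma<\delta$ and $n\delta<\pi$ for all $n$.

Let $\Gamma_1$ be the convex subgroup generated by $\delta$, and $\Gamma_0$ the
largest convex subgroup not containing $\delta$. By saturation, every cut in
$\Q\delta$ is realized by an element divisible by all $n$. So the $\Q$-vector
space of these elements of $\Gamma_1$ maps onto $\Gamma_1/\Gamma_0\simeq\R$, and
$\Gamma_1$ is the lexicographic product $\R\times\Gamma_0$. We have
$\gamma\in\Gamma_0$ and $\pi\notin\Gamma_1$.

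The field $k_1:=k((s^{\Gamma_0}))$ is imperfect. We choose
$t\in k_1\setminus k_1^p$ and a nonempty set $S\subseteq(k_1)_t$ of cardinality
at most $2^{\aleph_0}$. Let $K$ be the field given by Theorem~\ref{alg} for
$k_1$, $t$ and
\[
\Sigma:=\{t+x^{p^2}\mid x\in S\}.
\]
Since $1$ and $t$ are linearly independent over $k_1^{p^2}$, we have for all
$x\in k_1$:
\begin{equation}\label{code}
x\in S\quad\Longleftrightarrow\quad A_{t+x^{p^2}}\mbox{ has a gap in }K.
\end{equation}
Here, gaps in $K$ refer to its valuation $\bar w$ with value group $\R$. The
composition of $\bar w$ with the canonical valuation of $k_1$ has value group
$\Gamma_1$ and residue field $k$. With it, $K$ is an extension of the quotient
field $k(s^{\Gamma_1})$ of the group ring of $\Gamma_1$.

If $\pi=\infty$, let $R$ be the group ring $k[s^\Gamma]$. Otherwise, let $C$ be
the quotient field of a Cohen ring of $k$, valued so that $vp=\pi$, and let
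$R:=C[s^\Gamma]/(s^\pi-p)$. In both cases we set
$v\sum c_\alpha s^\alpha=\min(vc_\alpha+\alpha)$, where in the second case the
exponents are taken pairwise incongruent modulo $\Z\pi$. This defines a valuation
on the quotient field $F_1$ of $R$, with value group $\Gamma$ and residue field
$k$. Let $u$ be its coarsening belonging to $\Gamma_1$. Then
$F_1u=k(s^{\Gamma_1})\subset K$.

By (F4), followed by a maximal immediate extension, there is a maximal extension
$(F,u)$ of $(F_1,u)$ with $uF=uF_1$ and $Fu=K$. Let $w$ be the composition of $u$
with $\bar w$, and $v$ the composition of $w$ with the valuation of $k_1$. Then
$(F,v)$ is an immediate extension of $(F_1,v)$. By (F2), it is a model of
$T(k,\Gamma,\pi)$. We have $Fw=k_1$, and $\R$ is a convex subgroup of $wF$.

\begin{lemma}\label{define}
The ring $\cO_w$ and the set $\{x\in\cO_w\mid xw\in S\}$ are definable in $(F,v)$
with parameters.
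\end{lemma}
\begin{proof}
Take $c\in\cO_w$ with $cw\notin k_1^p$, and $b\in\cO_u$. If a pair $h$ does not
lie in $\cO_u$, then $w(b-A_c(h))$ is smaller than all elements of $\R$, by
(\ref{aniso}). Hence $b$ is a gap of $A_c$ in $(F,w)$ if and only if $bu$ is a gap
of $A_{cu}$ in $(K,\bar w)$.

Over $K$ the polynomials are additive, so a gap can be replaced by gaps whose
values are arbitrarily close to $0$. If $b'\in K$ and
$-\bar w(cu-cw)<\bar wb'<0$, then $b'$ is a gap of $A_{cu}$ if and only if it is
a gap of $A_{cw}$. Indeed, by (\ref{aniso}) only pairs $h$ with
$\nu(h)\geq\bar wb'$ matter, and for these, $A_{cu}(h)-A_{cw}(h)$ has positive
value.

We fix $c_0\in\cO_w$ with $c_0w\in\Sigma$. By the above, $A_{c_0}$ has a gap
$b_0\in\cO_u$ in $(F,w)$. Then
\begin{equation}\label{Ow}
\cO_w=\{z\in F\mid v(b_0-A_{c_0}(h))<vz\mbox{ for all pairs $h$ in $F$}\}.
\end{equation}
The same considerations show that $A_{cw}$ has a gap in $K$ if and only if $A_c$
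has a gap $b$ in $(F,w)$ with $wb\geq wb_0$. By (\ref{Ow}), this is an elementary
condition on $c$. We apply it to $c=\tilde t+x^{p^2}$, where $\tilde tw=t$, and use
(\ref{code}).
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{main}]
Take $(F,v)$ as above with $S=\F_p[t]$. By Lemma~\ref{define}, the ring $\F_p[t]$
is interpretable in $(F,v)$ with parameters. By R.~M.~Robinson \cite{Ro},
$(\N,+,\cdot)$ is interpretable in this ring with the parameter $t$. This proves
a). The theory of a structure that interprets $(\N,+,\cdot)$ with parameters is
hereditarily undecidable (\cite{TMR}), and $T(k,\Gamma,\pi)$ is a subtheory of the
theory of $(F,v)$.

For b), consider the following elementary sentence: there are $b_0$ and $c_0$
such that the right hand side of (\ref{Ow}) is the ring of a coarsening $w$ of
residue characteristic $p$ for which $A_{c_0}$ is admissible, $wp+wb_0\geq0$, and
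$b_0$ is a gap of $A_{c_0}$. It holds in $(F,v)$. By (F2) and Lemma~\ref{nogap},
it fails in every maximal field.

Let $(M,v)$ be a maximal immediate extension of $(F,v)$, and let $w$ also denote
its coarsening belonging to $\Gamma_0$. As $k_1$ is maximal, $Mw=k_1$. By
Lemma~\ref{nogap}, $b_0$ is reached by $A_{c_0}$ in $(M,w)$. Since $vM=vF$, there
is $z\in F$ with $wz\geq0$ such that the sentence
$\exists h:\,v(b_0-A_{c_0}(h))\geq vz$ holds in $M$. By (\ref{Ow}), it fails in
$F$. This proves b). The remaining assertions follow because $(M,v)$ is a model
of $T(k,\Gamma,\pi)$ with the same value group and residue field as $(F,v)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{converse}]
If $k$ is imperfect or $\Gamma$ is not $p$-divisible, then $(k,\Gamma,\infty)$ is
wild and Theorem~\ref{main} applies. Otherwise the models are tame fields of
equal characteristic. By \cite[Theorems~1.4 and~1.5]{K4}, the theory is then
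complete, and it is decidable if the theories of $k$ and $\Gamma$ are. The
converse of the last statement holds since residue field and value group are
interpretable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{laurent}]
We carry out the above construction with $k=\F_p$, $\Gamma_0=\Z$ and
$\Gamma=\Gamma_1=\R\times\Z$, which is a $\Z$-group. (Saturation was used only to
find $\Gamma_0$ and $\Gamma_1$.) Here $k_1=\F_p((t))=(k_1)_t$, so $S$ can be any
nonempty subset. Further, $u$ is trivial and $F=K$ is a model of (A$_t$).

The ring $\cO_w$ is the only ring strictly between $\cO_v$ and $K$. So by
quantifying over all $b_0,c_0$ for which (\ref{Ow}) defines such a ring, we obtain
a definition of $\cO_w$ that has no parameters and does not depend on $S$. We let
$\varphi(x)$ state that $x\in\cO_w$ and that $A_{t+x^{p^2}}$ has a gap in $(K,w)$.
By the proof of Lemma~\ref{define}, $\varphi$ is as required. Taking $S=\F_p[t]$,
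we obtain hereditary undecidability. Letting $S$ run through the nonempty subsets
of $\{t^n\mid n\geq1\}$, we obtain $2^{\aleph_0}$ models that are distinguished by
the sentences $\varphi(t^n)$.
\end{proof}

\subsection{The remaining invariants}
Finally, we show that the triples to which Theorem~\ref{main} does not apply are
accounted for by the three classes listed in the introduction.

\begin{proposition}\label{nonwild}
If $(k,\Gamma,\pi)$ is not wild, then the valuation of every
$\aleph_1$-saturated model of $T(k,\Gamma,\pi)$ is a composition of at most three
henselian valuations, each of which is trivial, or of residue characteristic $0$,
or of mixed characteristic with value group $\Z$, or tame.
\end{proposition}
\begin{proof}
Take such a model $(F,v)$. Let $\Delta_0$ be the largest convex subgroup of $vF$
that does not contain $vp$. By (F2), all components of $v$ are henselian and
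defectless. If $\Delta_0\neq0$, then $Fv$ is perfect and $\Delta_0$ is
$p$-divisible, as the triple is not wild. So the component with value group
$\Delta_0$ is trivial or tame. This settles the case $\pi=\infty$.

Otherwise, let $\Delta_1$ be the convex subgroup generated by $vp$. The component
with value group $vF/\Delta_1$ has residue characteristic $0$. The middle
component has mixed characteristic and the archimedean value group
$\Delta_1/\Delta_0$. If this group is not $\Z$, then by saturation it is $\R$, and
$\Delta_0\neq0$. The residue field of the middle component is then a tame field
and hence perfect. So the middle component is tame as well.
\end{proof}

\end{document}
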